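\documentclass[11pt,letterpaper]{article}
\usepackage[margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\allowdisplaybreaks

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\T}{\mathbb T}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\HB}{\mathbb B}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\ii}{\mathrm i}
\newcommand{\avg}[1]{\langle #1\rangle}
\newcommand{\ma}{\mathbf a}
\newcommand{\A}{\mathcal A}
\newcommand{\B}{\mathcal B}
\newcommand{\Q}{\mathcal Q}
\newcommand{\X}{\mathcal X}
\newcommand{\Wl}{W_{\mathrm{low}}}
\newcommand{\re}{\operatorname{Re}}
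\newcommand{\im}{\operatorname{Im}}

\begin{document}

\title{Nonlinear Landau Damping of the Maxwell--J\"uttner Equilibrium
with Perturbations Supported up to the Speed of Light}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove nonlinear Landau damping for the relativistic Vlasov--Poisson system
on the torus near thermal equilibrium, in every dimension and with no
restriction on the momentum support. The damping estimates hold if and only if
the torus is smaller than an explicit critical size; larger tori carry
arbitrarily small undamped nonlinear waves. The field decays like
$e^{-ct^{1/3}}$, and the exponent $1/3$ is optimal. We regard the sphere
$|v|=1$ as a wall at which the distribution vanishes to infinite order. This
vanishing exactly pays for the loss of regularity in the layers near the wall.
\end{abstract}

\setcounter{tocdepth}{1}
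\tableofcontents

\section{Introduction}

This paper concerns the relativistic Vlasov--Poisson system, written for a
perturbation $f(t,x,p)$ of a homogeneous equilibrium $\mu(p)$:
\begin{equation}\label{eq:rvp}
\begin{cases}
 \partial_tf+v\cdot\nabla_xf+E\cdot\nabla_p(\mu+f)=0,\\
 E=\iota\nabla\Delta^{-1}\rho,\qquad \rho=\int_{\R^d}f\dd p,\\
 f(t=0)=f_{\rm in}.
\end{cases}
\end{equation}
The position $x$ lies in $\T^d=(\R/2\pi\Z)^d$, $d\ge1$, and $\Delta^{-1}$
annihilates constants. The sign $\iota=1$ describes a plasma with a
neutralizing background, and $\iota=-1$ an attractive force. A particle with
momentum $p\in\R^d$ has energy and velocity
\[
 \gamma=\sqrt{1+|p|^2},\qquad v=p/\gamma .
\]
The basic equilibrium is the thermal one, the Maxwell--J\"uttner distribution
\begin{equation}\label{eq:juttner}
 \mu_{\rm J}(p)=n_0e^{-\beta\gamma},\qquad n_0,\beta>0 .
\end{equation}
A torus of side $2\pi\ell$ is reduced to $\T^d$ by a rescaling which replaces
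$n_0$ by $\ell^2n_0$.

In the Newtonian model, where $v=p$, the decay of the field predicted by
Landau \cite{L46} is well understood on the torus. Mouhot and Villani
\cite{MV11} proved it for the nonlinear equation. Bedrossian, Masmoudi, and
Mouhot \cite{BMM16} allowed all data whose Fourier transform decays like
$e^{-\lambda|k,\eta|^s}$ with $s>1/3$, and Grenier, Nguyen, and Rodnianski
\cite{GNR21} gave a shorter proof. Ionescu, Pausader, Wang, and Widmayer
\cite{IPWW24} reached the endpoint $s=1/3$, the Gevrey-3 class. This threshold
comes from chains of plasma echoes; see \cite{MV11,B21}.

The relativistic theory is mostly linear. Schlickeiser \cite{S94} found that
thermal plasma oscillations below a critical wave number travel faster than
light and are undamped. Young \cite{Y15} proved stretched exponential decay of
each linear mode above that wave number. For the linear theory in the whole
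space we refer to Han-Kwan, Nguyen, and Rousset \cite{HNR24} and to Li, Nguyen,
and Xue \cite{LNX26}. The closest nonlinear result is a conditional theorem of
Young \cite{Y16}. It assumes that the solution is global, that its norms are
continuous, and that it obeys at all times a ``reverse Poincar\'e inequality''
which expresses that little mass lies near $|v|=1$.

There are two obstacles to an unconditional theorem for \eqref{eq:juttner}.
First, phase mixing requires Gevrey regularity in $v$, and in this variable the
force acts through the matrix
\begin{equation}\label{eq:a}
 \ma(v)=\nabla_pv=\sqrt{1-|v|^2}\,(I-v\otimes v).
\end{equation}
This matrix is not smooth on the closed unit ball, and for $d\ge2$ it is not
even Lipschitz. Second, $\mu_{\rm J}=n_0\exp(-\beta(1-|v|^2)^{-1/2})$ is
Gevrey-3 in $v$ and no better. It therefore sits exactly at the echo threshold,
outside the range of the scheme of \cite{BMM16} on which \cite{Y16} is built.

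A related boundary problem was recently solved for the two-dimensional Euler
equation. Ionescu and Jia \cite{IJ20} had proved inviscid damping in a channel
for vorticity supported away from the walls. He, Iyer, and Zhao \cite{HIZ26}
replaced that assumption by vanishing like $\exp(-c\,{\rm dist}^{-\alpha})$
with $\alpha>s/(1-s)$. Their idea is that this vanishing pays for the Gevrey
loss in each dyadic layer near the wall, and that it persists because the
normal drift vanishes at the wall and is integrable in time. We apply this idea
with the sphere $|v|=1$ as the wall. The thermal tail has $\alpha=1/2$ and the
echoes require $s=1/3$, so we must work at the endpoint $\alpha=s/(1-s)$.

\subsection{Statement and discussion}

\subsubsection{Regularity and vanishing at the speed of light}

The map $p\mapsto(v,w)=(p/\gamma,1/\gamma)$ sends $\R^d$ onto the curved part
of the boundary of the half-ball
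\[
 \HB=\{(v,w)\in\R^d\times\R:\ |v|^2+w^2\le1,\ w\ge0\}.
\]
A function $h\in C^\infty(\T^d\times\HB)$ is \emph{flat} if it vanishes with
all its derivatives on $\{w=0\}$. It is a \emph{lift} of $f$ if it is flat and
\begin{equation}\label{eq:lift}
 f(x,p)=\gamma^{-d-2}h(x,p/\gamma,1/\gamma).
\end{equation}
The prefactor is the Jacobian in $\dd v=\gamma^{-d-2}\dd p$. For radii
$\mathbf R=(R_x,R_v,R_w)$ and multi-indices $\nu=(\nu_x,\nu_v,\nu_w)$, we use
the Gevrey-2 norms
\begin{equation}\label{eq:norm}
 \|h\|_{\mathbf R}=\sum_\nu
 \frac{R_x^{|\nu_x|}R_v^{|\nu_v|}R_w^{\nu_w}}{\nu!\,|\nu|!}
 \|\partial^\nu h\|_{L^\infty(\T^d\times\HB)},\qquad
 \|f\|_{\X_R}=\inf_{h\text{ lift of }f}\|h\|_{(R,R,R)} .
\end{equation}
For small $R$ the space $\X_R$ contains $\mu_{\rm J}$. The union of these
spaces contains all compactly supported Gevrey-2 functions of $(x,p)$. It also
contains all local thermal states $n(x)e^{-\beta(x)(\gamma-u(x)\cdot p)}$ with
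analytic coefficients, $\beta>0$ and $|u|<1$; see Lemma~\ref{lem:examples}.

We write $\avg{k,\eta}=(1+|k|^2+|\eta|^2)^{1/2}$, similarly for other numbers
of arguments, and
\[
 \widehat\rho_k=\frac1{(2\pi)^d}\int_{\T^d}\rho\,e^{-\ii k\cdot x}\dd x,\qquad
 \widehat q_k(\eta)=\frac1{(2\pi)^d}\iint_{\T^d\times\R^d}
 q(x,v)e^{-\ii k\cdot x-\ii\eta\cdot v}\dd v\dd x .
\]
For $k\in\Z^d\setminus\{0\}$ put
$K_k(t)=-\ii\iota|k|^{-2}\int k\cdot\nabla_p\mu\,e^{-\ii tk\cdot v}\dd p$.
Linear stability is expressed by the Penrose condition
\begin{equation}\label{eq:penrose}
 \mathcal D_k(z):=1+\int_0^\infty e^{-zt}K_k(t)\dd t\ne0
 \qquad\text{for all }k\ne0,\ \re z\ge0 .
\end{equation}

\subsubsection{Main results}

\begin{theorem}[Nonlinear damping]\label{thm:main}
Let $d\ge1$, $\iota=\pm1$, $R>0$, and let $\mu=\mu(p)\ge0$ belong to $\X_R$ and
satisfy \eqref{eq:penrose}. There are $\lambda_\infty,\eps_0,C>0$ such that,
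for real data with $\|f_{\rm in}\|_{\X_R}\le\eps\le\eps_0$, the system
\eqref{eq:rvp} has a global smooth solution with the following properties for
all $t\ge0$.
\begin{enumerate}[(i)]
\item The exponential tail persists:
$\|e^{\lambda_\infty\gamma}f(t)\|_{L^\infty}\le C\eps$.
\item The solution scatters: there is $f_\infty(x,p)$ such that
\[
 \bigl\|\gamma^{d+2}\bigl(f(t,x+tv,p)-f_\infty(x,p)\bigr)\bigr\|_{L^\infty}
 \le C\eps e^{-\lambda_\infty t^{1/3}} .
\]
\item The density and the field are damped:
\[
 |\widehat\rho_k(t)|\le C\eps e^{-\lambda_\infty\avg{k,kt}^{1/3}}\quad(k\ne0),
 \qquad \|E(t)\|_{L^\infty}\le C\eps e^{-\lambda_\infty t^{1/3}} .
\]
\end{enumerate}
\end{theorem}

The solution is unique in the class described in Lemma~\ref{lem:local}. For the
thermal equilibrium, define
\begin{equation}\label{eq:kappa}
 \kappa(\zeta)=\Bigl(\beta\int_{\R^d}\frac{v_1^2}{\zeta^2-v_1^2}\,
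 \mu_{\rm J}\dd p\Bigr)^{1/2}\quad(\zeta\ge1),\qquad \kappa_0=\kappa(1).
\end{equation}
The number $\kappa_0$ is the critical wave number of the linear theory
\cite{S94,Y15}.

\begin{theorem}[The thermal plasma]\label{thm:thermal}
Let $\iota=1$ and $\mu=\mu_{\rm J}$, and let $R>0$ be so small that
$\mu_{\rm J}$ and $e^{-\beta\gamma/2}$ belong to $\X_R$.
\begin{enumerate}[(i)]
\item The conclusion of Theorem~\ref{thm:main} holds if and only if
$\kappa_0<1$.
\item If $\kappa_0>1$, then \eqref{eq:rvp} has travelling wave solutions
$f(x_1-\zeta t,p)$ with $\zeta>1$, $\mu+f>0$ and $E\not\equiv0$, which are
arbitrarily small in $\X_R$.
\item If $\kappa_0<1$, the exponent $1/3$ is optimal. For all small $\delta>0$,
the solution with $f_{\rm in}=\delta(1+\cos x_1)e^{-\beta\gamma/2}$ satisfies
\[
 \limsup_{t\to\infty}\,e^{(4\beta+33)t^{1/3}}\|E(t)\|_{L^\infty}=\infty .
\]
\end{enumerate}
\end{theorem}

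\begin{remark}
Theorem~\ref{thm:main} makes none of the three a priori assumptions of
\cite{Y16}. To our knowledge it is the first nonlinear Landau damping theorem
for the collisionless relativistic thermal equilibrium. For $\iota=-1$ it
applies to $\mu_{\rm J}$ under the Jeans condition
$\beta\int\mu_{\rm J}\dd p<1$; see Lemma~\ref{lem:dispersion}.
\end{remark}

\begin{remark}
Let $d=3$, $\iota=1$, and $\mu=\mu_{\rm J}$. Suppose that $f_{\rm in}$ depends
only on $(x_1,p_1,p_2^2+p_3^2)$ and is even under $(x,p)\mapsto(-x,-p)$. These
symmetries persist, so the current is parallel to $e_1$ and has mean zero. The
solution then solves the relativistic Vlasov--Maxwell system with zero magnetic
field. General electromagnetic perturbations are not treated here.
\end{remark}

\begin{remark}
Flatness and Gevrey-2 regularity in $(v,w)$ imply Gevrey-3 regularity in $v$
(Proposition~\ref{prop:trace}). We do not claim that the Gevrey-2 hypothesis is
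necessary.
\end{remark}

\section{Outline}

\subsection{Layer count and key observations}

This subsection is motivation only. Let $\mathbf d(v)=1-|v|^2$. On the layer
$\mathbf d\approx2^{-n}$, the function $\sqrt{\mathbf d}$ is analytic with
radius about $2^{-n}$, which corresponds to Fourier decay
$e^{-c2^{-n}|\eta|}$. Against a Gevrey-3 weight, the layer therefore costs
\[
 \sup_\eta e^{\lambda|\eta|^{1/3}-c2^{-n}|\eta|}=e^{C\lambda^{3/2}2^{n/2}},
\]
while a thermal tail gains $e^{-c\beta2^{n/2}}$. This is the competition used
in \cite[Section~2.1]{HIZ26}. Here the two powers of $2^n$ coincide, and the
gain wins only for small $\lambda$. Compactly supported cutoffs would cost a
larger power, so we do not use the partition of unity or the Newton increments
of \cite{HIZ26}. Three observations take their place.

First, the characteristic equations are polynomial in $(v,w)$, and the drift
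normal to $\{w=0\}$ is $-w^2v\cdot E$. As in \cite{HIZ26}, it vanishes at the
wall and is integrable in time. We can thus propagate Gevrey-2 regularity of
the lift with a radius in $w$ that stays bounded below, although the radii in
$x$ and $v$ decay like powers of $t$. The layer count turns this into Gevrey-3
control of the profile at frequencies above $(1+t)^6$.

Second, on functions supported in the unit ball, multiplication by $\ma$ loses
at most $d/2$ derivatives and no Gevrey radius. We prove this by splitting
$\mathbf d^{-1/2}$ into dyadic layers which are entire functions.

Third, at frequencies below $(1+t)^6$ a loss of finitely many derivatives costs
only a power of $t$. The decay of the field absorbs it. No commutator with the
singular matrix $\ma$ is needed.

\subsection{Compactified coordinates}

Let $m$ be a lift of $\mu$ with $\|m\|_{(R,R,R)}<\infty$. Freezing $x$, we may
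assume $m=m(v,w)$. Let $h_{\rm in}$ be a real lift of $f_{\rm in}$ with norm at
most $2\eps$. Since $\nabla_pv=w(I-v\otimes v)$ and $\nabla_pw=-w^2v$, the
function \eqref{eq:lift} solves \eqref{eq:rvp} whenever $h$ solves
\begin{equation}\label{eq:lifted}
\begin{gathered}
 \partial_th+v\cdot\nabla_xh+E\cdot\mathbf X(m+h)=0
 \quad\text{on }\T^d\times\HB,\qquad h(0)=h_{\rm in},\\
 \mathbf X=w(I-v\otimes v)\nabla_v-w^2v\,\partial_w-(d+2)wv,\qquad
 E=\iota\nabla\Delta^{-1}\rho,\qquad\rho=\int h^\flat\dd v .
\end{gathered}
\end{equation}
Here the \emph{trace} of a flat function is
\[
 h^\flat(x,v)=h\bigl(x,v,\sqrt{1-|v|^2}\bigr)\quad(|v|<1),\qquad
 h^\flat(x,v)=0\quad(|v|\ge1).
\]
The trace is smooth on $\T^d\times\R^d$, because each of its derivatives is a
finite sum of flat functions times powers of $1/w$. By Lemma~\ref{lem:local},
\eqref{eq:lifted} has a smooth flat solution on a maximal interval $[0,T^*)$.

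We replace $R$ by $\min\{R/2,1\}$, so that from now on $R\le1$ and
$\|\mathbf Xm\|_{(R,R,R)}<\infty$. Constants $C,c>0$ may depend on $d,R,\mu$,
but not on $\eps$ or on time.

The functions $g=h^\flat$ and $M=m^\flat$ are the densities of $f$ and $\mu$
with respect to $\dd v$. Hence
\[
 \partial_tg+v\cdot\nabla_xg+\nabla_v\cdot\bigl(\ma E\,(M+g)\bigr)=0 .
\]
Define the profile $q(t,x,v)=g(t,x+tv,v)$. It is supported in $|v|\le1$, and
\[
 \widehat q_k(t,\eta)=\widehat g_k(t,\eta-kt),\qquad
 \widehat\rho_k(t)=\widehat q_k(t,kt),\qquad
 \widehat E_k=-\ii\iota k|k|^{-2}\widehat\rho_k,\qquad\widehat E_0=0 .
\]
Its equation is $\partial_t\widehat q_k=-\mathcal L_k-\mathcal N_k$, where
\begin{equation}\label{eq:LN}
\begin{aligned}
 \mathcal L_k(t,\eta)&=\ii(\eta-kt)\cdot\widehat{\ma M}(\eta-kt)\,\widehat E_k(t),\\
 \mathcal N_k(t,\eta)&=\sum_{l\ne0}\ii(\eta-kt)\cdot
   \widehat{\ma q}_{k-l}(t,\eta-lt)\,\widehat E_l(t).
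\end{aligned}
\end{equation}
Integration by parts gives
$K_k(t)=\iota t|k|^{-2}\,k\cdot\widehat{\ma M}(kt)k$. Integrating the profile
equation and setting $\eta=kt$, we obtain for $k\ne0$
\begin{equation}\label{eq:volterra}
 \widehat\rho_k(t)+\int_0^tK_k(t-s)\widehat\rho_k(s)\dd s
 =S_k(t):=\widehat q_k(0,kt)-\int_0^t\mathcal N_k(s,kt)\dd s .
\end{equation}

\subsection{Parameters, weights, and the bootstrap assumption}

For the lift we use the radii
\begin{equation}\label{eq:radii}
 R_x(t)=\frac R{1+t},\qquad R_v(t)=\frac R{(1+t)^2},\qquad
 R_w(t)=\frac R2\Bigl(1+\frac1{1+t}\Bigr),
\end{equation}
and we abbreviate $\|h\|_t=\|h\|_{\mathbf R(t)}$. Let $\lambda=\lambda(d,R)>0$
be the constant of Proposition~\ref{prop:trace} below. For $r\ge1$ define
\begin{equation}\label{eq:W}
 W(t,r)=\lambda r^{1/3}+\frac\lambda4\,\frac{r^{2/3}}{(r^{2/3}+t)^{1/2}},
 \qquad \Wl(r)=\frac34\lambda r^{1/3}.
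\end{equation}
The second term of $W$ decreases on the time scale $t\approx r^{2/3}$. It is a
variant of the critical weight introduced in \cite{IPWW24}.

We call $V\in C^1([1,\infty))$ \emph{admissible} if it is a convex function of
$\log r$ and $\frac\lambda4r^{-2/3}\le V'(r)\le\frac\lambda2r^{-2/3}$. Both
$W(t,\cdot)$ and $\Wl$ are admissible (Lemma~\ref{lem:weight}). Put
\[
 |q|_V=\sup_{k,\eta}e^{V(\avg{k,\eta})}|\widehat q_k(\eta)| .
\]
The quantities to be controlled are
\begin{equation}\label{eq:functionals}
\begin{gathered}
 \A(T)=\sup_{t\le T}\sup_{k\ne0}e^{W(t,\avg{k,kt})}|\widehat\rho_k(t)|,\qquad
 \Q(T)=\sup_{t\le T}\Bigl(\frac{|q(t)|_{W(t,\cdot)}}{1+t}+|q(t)|_{\Wl}\Bigr),\\
 \B(T)=\eps+\A(T)+\Q(T).
\end{gathered}
\end{equation}
The bootstrap assumption, with constant $A$, involves only finitely many modes:
\begin{equation}\label{eq:boot}
 |\widehat\rho_k(t)|\le Ae^{-\lambda\avg{k,kt}^{1/3}}
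 \qquad\text{for }0\le t\le T,\quad0<|k|\le2(1+t)^3 .
\end{equation}

\begin{proposition}[Bootstrap improvement]\label{prop:boot}
There are $\eps_1,C_0>0$ such that the following holds for all sufficiently
small $\eps$. If $0\le T<T^*$ and \eqref{eq:boot} holds with $A=\eps_1$, then
\[
 \B(T)+\sup_{t\le T}\|h(t)\|_t\le C_0\eps .
\]
\end{proposition}

Sections~\ref{sec:boundary}--\ref{sec:closing} prove this proposition.
Section~\ref{sec:proof} deduces the theorems.

\section{Boundary estimates}\label{sec:boundary}

\subsection{Main estimates}

The two results of this section concern arbitrary functions, not only
solutions.

\begin{proposition}[Trace estimate]\label{prop:trace}
There is $\lambda=\lambda(d,R)>0$ with the following property. If $t\ge0$, $h$
is flat, and $q(x,v)=h^\flat(x+tv,v)$, then
\[
 |\widehat q_k(\eta)|\le C\|h\|_t\,e^{-2\lambda r^{1/3}}
 \qquad\text{whenever }r=\avg{k,\eta}\ge(1+t)^6 .
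\]
\end{proposition}

\begin{proposition}[Multiplication without loss of radius]\label{prop:mult}
Let $q$ be continuous and supported in $|v|\le1$, and let $V$ be admissible.
Then, with $C$ independent of $V$,
\[
 |\widehat{\ma q}_k(\eta)|\le C\,r^{d/2}e^{-V(r)}|q|_V,\qquad r=\avg{k,\eta}.
\]
\end{proposition}

By the Leibniz rule and $|\nu|!\ge|\alpha|!\,|\nu-\alpha|!$, the norms
$\|\cdot\|_{\mathbf R}$ are submultiplicative. The same is true of their
truncations to $|\nu|\le J$. In particular, multiplication by a fixed
polynomial in $(v,w)$ is bounded for $\|\cdot\|_t$, uniformly in $t$. At $t=0$
Proposition~\ref{prop:trace} covers all frequencies. Applied to $h_{\rm in}$
and to $w(I-v\otimes v)m$, it gives
\begin{equation}\label{eq:data}
 |\widehat q_k(0,\eta)|\le C\eps e^{-2\lambda\avg{k,\eta}^{1/3}},\qquad
 |\widehat{\ma M}(\xi)|\le Ce^{-2\lambda|\xi|^{1/3}} .
\end{equation}

\subsection{Proof of the trace estimate}

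\begin{proof}[Proof of Proposition~\ref{prop:trace}]
\emph{Step 1: derivatives of the trace.}
Fix $|v|<1$ and an index $i$, and put $w=\sqrt{1-|v|^2}$. The function
\[
 \omega(z)=(w^2-2zv_i-z^2)^{1/2}-w
\]
is holomorphic on $|z|\le w^2/4$, vanishes at $0$, and satisfies
$|\omega|\le w$ there. Let $\omega_{j,l}$ be the coefficient of $z^l$ in
$\omega^j$. It vanishes for $j>l$, and Cauchy's inequality gives the loss in
the layer $\mathbf d=w^2$:
\begin{equation}\label{eq:loss}
 |\omega_{j,l}|\le4^lw^{j-2l}.
\end{equation}
Since $h^\flat(x,v+ze_i)=h(x,v+ze_i,w+\omega(z))$ for small real $z$, comparing
Taylor coefficients yields
\[
 \frac{\partial_{v_i}^Nh^\flat(x,v)}{N!}
 =\sum_{l=0}^N\sum_{j=0}^l
 \frac{\partial_{v_i}^{N-l}\partial_w^jh(x,v,w)}{(N-l)!\,j!}\,\omega_{j,l}.
\]
The segment from $(v,0)$ to $(v,w)$ lies in $\HB$. Taylor's formula on this
segment and flatness give the matching gain:
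\begin{equation}\label{eq:gain}
 |\partial_{v_i}^{N-l}\partial_w^jh(x,v,w)|
 \le\frac{w^{2l-j}}{(2l-j)!}\|\partial_{v_i}^{N-l}\partial_w^{2l}h\|_{L^\infty}
 \le\frac{w^{2l-j}}{(2l-j)!}\,
 \frac{(N-l)!\,(2l)!\,(N+l)!}{R_v^{N-l}R_w^{2l}}\|h\|_t .
\end{equation}
The powers of $w$ in \eqref{eq:loss} and \eqref{eq:gain} cancel. Using
$\sum_j\binom{2l}j\le4^l$ and $N!\,(N+l)!\le N^{2N}(2N)^l$, we obtain
\begin{equation}\label{eq:derivatives}
 |\partial_{v_i}^Nh^\flat|\le
 \Bigl(\frac{N^2}{R_v}+\frac{32N^3}{R_w^2}\Bigr)^N\|h\|_t,\qquad
 |\partial_{x_i}^Nh^\flat|\le\Bigl(\frac{N^2}{R_x}\Bigr)^N\|h\|_t .
\end{equation}
The second bound is immediate from \eqref{eq:norm}.

\emph{Step 2: Fourier decay.}
The claim is trivial for $r\le3$, so let $r\ge3$. Put $\xi=\eta-kt$, so that
$\widehat q_k(\eta)=\widehat{h^\flat}_k(\xi)$. Since $r\le1+(1+t)|k|+|\xi|$,
\[
 |k|\ge\frac r{3(1+t)}\qquad\text{or}\qquad|\xi|\ge\frac r3 .
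\]
Take $N=\lfloor2\lambda r^{1/3}\rfloor$. By \eqref{eq:radii} and
$(1+t)^2\le r^{1/3}$,
\[
 \frac{N^2}{R_x}\le\frac{4\lambda^2}R\,\frac r{1+t},\qquad
 \frac{N^2}{R_v}+\frac{32N^3}{R_w^2}
 \le\Bigl(\frac{4\lambda^2}R+\frac{1024\lambda^3}{R^2}\Bigr)r .
\]
Fix $\lambda$ so that the last parenthesis is at most $(3e\sqrt d)^{-1}$.
Integrate by parts $N$ times, in the direction of the largest component of $k$
in the first case and of $\xi$ in the second. Then \eqref{eq:derivatives} gives
$|\widehat q_k(\eta)|\le Ce^{-N}\|h\|_t$.
\end{proof}

\subsection{Proof of the multiplication estimate}

\begin{proof}[Proof of Proposition~\ref{prop:mult}]
Normalize $|q|_V=1$.

\emph{Step 1: complex frequencies.} We claim that
\begin{equation}\label{eq:complex}
 |\widehat q_k(\eta+\ii\xi)|\le e^{|\xi|-V(\avg{k,\eta,\xi})},
 \qquad\eta,\xi\in\R^d .
\end{equation}
For $z\in\mathbb C$ put $r(z)=(1+|k|^2+\sum_j|\eta_j+z\xi_j|^2)^{1/2}$. The
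function $\log r(z)$ is subharmonic, and $V$ is convex and increasing in
$\log r$. Hence
\[
 u(z)=\log|\widehat q_k(\eta+z\xi)|+V(r(z))-|\xi|\im z
\]
is subharmonic. On the real axis $u\le0$. The support condition gives
$u(z)\le C'(1+|z|^{1/3})$ for $\im z\ge0$, with $C'$ independent of $z$. By the
Phragm\'en--Lindel\"of principle for a half-plane, $u(\ii)\le0$. This is
\eqref{eq:complex}.

Cauchy's formula on circles of radius one, \eqref{eq:complex}, and
$V'\le\lambda/2$ show that $|v_jq|_V\le C|q|_V$. Since $\ma$ is a polynomial
matrix times $\mathbf d^{-1/2}$, it remains to estimate the Fourier transform
of $\mathbf d^{-1/2}q$.

\emph{Step 2: dyadic layers.} On the open unit ball,
\[
 \mathbf d^{-1/2}=\sum_{n\ge0}\Psi_n,\qquad
 \Psi_n(v)=\frac1{\sqrt\pi}\int_{I_n}\sigma^{-1/2}e^{-\sigma\mathbf d(v)}\dd\sigma,
\]
where $I_0=(0,1]$ and $I_n=(2^{n-1},2^n]$ for $n\ge1$. The identity
$e^{\sigma|v|^2}=(4\pi\sigma)^{-d/2}\int e^{\xi\cdot v-|\xi|^2/4\sigma}\dd\xi$
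gives
\[
 \widehat{(e^{-\sigma\mathbf d}q)}_k(\eta)
 =(4\pi\sigma)^{-d/2}\int_{\R^d}e^{-\sigma-|\xi|^2/4\sigma}\,
 \widehat q_k(\eta+\ii\xi)\dd\xi .
\]
Put $b_\sigma(\xi)=e^{-(|\xi|-2\sigma)^2/8\sigma}$. By \eqref{eq:complex},
\[
 \bigl|\widehat{(e^{-\sigma\mathbf d}q)}_k(\eta)\bigr|
 \le(4\pi\sigma)^{-d/2}\int b_\sigma^2\,e^{-V(\avg{k,\eta,\xi})}\dd\xi
 \le C(1+\sigma)^{\frac{d-1}2}\sup_\xi b_\sigma(\xi)e^{-V(\avg{k,\eta,\xi})}.
\]
The supremum never exceeds $e^{-V(r)}$. For $\sigma\ge8r$ it is at most
$e^{-V(r)-c\sigma^{1/3}}$. Indeed, $b_\sigma\le e^{-\sigma/8}$ if
$|\xi|\le\sigma$, while for $|\xi|\ge\sigma$
\[
 V(\avg{k,\eta,\xi})-V(r)\ge\tfrac34\lambda(\sigma^{1/3}-r^{1/3})
 \ge\tfrac38\lambda\sigma^{1/3}.
\]
Consequently
\[
 |\widehat{\Psi_nq}_k(\eta)|\le C2^{nd/2}e^{-V(r)}\times
 \begin{cases}1,&2^n<16r,\\ e^{-c2^{n/3}},&2^n\ge16r.\end{cases}
\]
The series $\sum_n\Psi_nq$ converges in $L^1$, because $\mathbf d^{-1/2}$ is
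integrable on the ball. Summing over $n$ finishes the proof.
\end{proof}

\section{Propagation of the boundary vanishing}

The next estimate uses factorial norms with shrinking radii, a classical
device; compare \cite{KV11,GNR21} and \cite[Appendix~A]{HIZ26}. What matters
here is that $R_w$ stays bounded below, and that only the modes in
\eqref{eq:boot} enter.

\begin{proposition}\label{prop:lift}
There is $\eps_1>0$ such that, if \eqref{eq:boot} holds and $A,\eps\le\eps_1$,
then $\|h(t)\|_t\le C(\eps+A)$ for $0\le t\le T$.
\end{proposition}

\begin{proof}
Fix $J\ge1$. In this proof all norms $\|\cdot\|_t$ are truncated to
$|\nu|\le J$, and all constants are independent of $J$. The function
$Y(t)=\|h(t)\|_t$ is then finite and Lipschitz on $[0,T]$. Write $\tau=1+t$.

\emph{Step 1: the field.} We show that
\begin{equation}\label{eq:field}
 \|E(t)\|_t\le C\tau^{-3}(Y(t)+A).
\end{equation}
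Let $\chi\in C_c^\infty(\R^d;[0,1])$ equal one for $|\xi|\le1$ and vanish for
$|\xi|\ge2$. Split $E=E^{\rm lo}+E^{\rm hi}$ with the multipliers
$\chi(k/\tau^3)$ and $1-\chi(k/\tau^3)$. With
$\psi(\xi)=(\chi(\xi/2)-\chi(\xi))\xi/|\xi|^2\in C_c^\infty$,
\[
 \bigl(1-\chi(k/\tau^3)\bigr)\frac k{|k|^2}
 =\sum_{j\ge0}\frac1{2^j\tau^3}\,\psi\Bigl(\frac k{2^j\tau^3}\Bigr).
\]
By Poisson summation, this multiplier has a kernel of $L^1(\T^d)$ norm at most
$C\tau^{-3}$. Thus
$\|E^{\rm hi}\|_t\le C\tau^{-3}\|\rho\|_t\le C\tau^{-3}Y$.

For the low modes, we have
$\|e^{\ii k\cdot x}\|_t\le\sum_N(d|k|/\tau)^N/N!^2\le e^{2(d|k|/\tau)^{1/2}}$
and $\avg{k,kt}^{1/3}\ge\frac34(|k|\tau)^{1/3}$. If $|k|\le2\tau^3$, then
$(|k|/\tau)^{1/2}\le2\tau^{-1/3}(|k|\tau)^{1/3}$. So \eqref{eq:boot} gives
\[
 \|E^{\rm lo}\|_t\le CA\sum_{0<|k|\le2\tau^3}
 \exp\Bigl(\bigl(4\sqrt d\,\tau^{-1/3}-\tfrac34\lambda\bigr)(|k|\tau)^{1/3}\Bigr)
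 \le CA\tau^{-3}.
\]
In the last step, the exponent is at most $-\frac\lambda2(|k|\tau)^{1/3}$ for
large $\tau$, and the sum is bounded for bounded $\tau$. This proves
\eqref{eq:field}.

\emph{Step 2: the transport estimate.}
Write \eqref{eq:lifted} as $(\partial_t+B\cdot\nabla_{x,v,w})h=Z$, where
\[
 B=\bigl(v,\ w(I-v\otimes v)E,\ -w^2v\cdot E\bigr),\qquad
 Z=(d+2)w(v\cdot E)h-E\cdot\mathbf Xm .
\]
The flow of $B$ preserves $\T^d\times\HB$; see \eqref{eq:invariance}.
Differentiating the equation and integrating along the flow gives, for almost
every $t$,
\[
 \frac{\dd}{\dd t}\|\partial^\nu h\|_{L^\infty}\le\|\partial^\nu Z\|_{L^\infty}
 +\sum_{i=1}^{2d+1}\sum_{0\ne\alpha\le\nu}\binom\nu\alpha
 \|\partial^\alpha B_i\|_{L^\infty}\|\partial^{\nu-\alpha+e_i}h\|_{L^\infty}.
\]
Let $R_i$ be the radius attached to the $i$th variable, and regard the norm as
a polynomial in these $2d+1$ radii. Put $\nu'=\nu-\alpha+e_i$. Then
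$|\nu'|\le|\nu|$. Also $|\alpha|!\,|\nu'|!\le|\nu|!$, because
$\binom{N+1}j\ge N+1$ for $1\le j\le N$. Therefore
\[
 \frac{\mathbf R^\nu}{\nu!\,|\nu|!}\binom\nu\alpha
 \le\frac{\mathbf R^\alpha}{\alpha!\,|\alpha|!}\;
 \partial_{R_i}\Bigl(\frac{\mathbf R^{\nu'}}{\nu'!\,|\nu'|!}\Bigr).
\]
Let $\|\cdot\|_t'$ be the norm without its term $\nu=0$. Summing over
$|\nu|\le J$, we obtain
\begin{equation}\label{eq:Y}
 \dot Y\le\sum_i\bigl(\dot R_i+\|B_i\|_t'\bigr)\,
 \partial_{R_i}\|h\|_{\mathbf R}+C\|E\|_t(1+Y).
\end{equation}
For the $x$ variables the parenthesis equals $\dot R_x+R_v=0$. For the
variables $v$ and $w$, \eqref{eq:radii} and \eqref{eq:field} bound it by
$\tau^{-3}(-R/2+C(Y+A))$. Hence there is $c_0\in(0,1)$ such that
$\dot Y\le C\tau^{-3}(Y+A)$ as long as $Y+A\le c_0$. Gronwall's inequality then
gives $Y+A\le C(\eps+A)$. If $\eps_1$ is small this is less than $c_0$, so by
continuity the bound holds on all of $[0,T]$. Finally let $J\to\infty$.
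\end{proof}

\section{Reaction and transport estimates}\label{sec:nonlinear}

In this section and the next, assume \eqref{eq:boot} with $A=\eps_1$, and let
$\eps\le\eps_1$. By Propositions~\ref{prop:lift} and~\ref{prop:trace}, the
weighted expressions in \eqref{eq:functionals} tend to zero at high frequency,
uniformly on $[0,T]$. They are also continuous in $(t,\eta)$. Hence $\B$ is
finite and continuous on $[0,T]$.

Fix $T'\le T$, write $\A,\Q,\B$ for the values at $T'$, and let
$0\le s\le t\le T'$. Proposition~\ref{prop:lift} on $[0,T']$, with
$A=\min\{\A,\eps_1\}$, gives
\begin{equation}\label{eq:hB}
 \|h(s)\|_s\le C\B .
\end{equation}

\begin{lemma}[Bootstrap consequences]
With $r=\avg{k,\eta}$,
\begin{align}
 |\widehat{\ma q}_k(s,\eta)|&\le C\B\,e^{-\frac23\lambda r^{1/3}},
 \label{eq:aq-low}\\
 r\,|\widehat{\ma q}_k(s,\eta)|&\le C\B\,(1+s)^{3d+7}e^{-W(s,r)}.
 \label{eq:aq-high}
\end{align}
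\end{lemma}

\begin{proof}
The first bound follows from Proposition~\ref{prop:mult} with $V=\Wl$. For
$r\le(1+s)^6$, the second follows from the same proposition with
$V=W(s,\cdot)$, since $(1+s)r^{1+d/2}\le(1+s)^{3d+7}$. For $r\ge(1+s)^6$, apply
Proposition~\ref{prop:trace} to the flat function $w(I-v\otimes v)h(s)$, and
use \eqref{eq:hB} and $W\le\frac54\lambda r^{1/3}$.
\end{proof}

In the sum defining $\mathcal N_k(s,\eta)$, denote the output, field, and
profile frequencies by
\[
 r=\avg{k,\eta},\qquad r_1=\avg{l,ls},\qquad r_2=\avg{k-l,\eta-ls}.
\]
They satisfy
\begin{equation}\label{eq:freq}
 r\le r_1+r_2,\qquad|\eta-ks|\le(1+s)r_2,\qquad r_1\ge\max\{|l|,s\}.
\end{equation}
Since $r_2\ge\max\{|k-l|,|\eta-ls|\}$, we also have
\begin{equation}\label{eq:time}
 \int_0^\infty r_2\,e^{-\frac\lambda6r_2^{1/3}}\dd s
 \le\frac C{|l|}e^{-c|k-l|^{1/3}} .
\end{equation}
Split $\mathcal N_k=\mathcal R_k+\mathcal T_k$. The reaction term
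$\mathcal R_k$ contains the indices $l$ with $r_2\le r_1$, and the transport
term $\mathcal T_k$ contains the others.

\begin{lemma}[Pointwise bounds]
For every admissible $V$,
\begin{align}
 e^{V(r)}|\mathcal L_k(s,\eta)|
 &\le Ce^{V(\avg{k,ks})}|\widehat\rho_k(s)|\,
   e^{-\frac\lambda4|\eta-ks|^{1/3}}\mathbf 1_{k\ne0},\label{eq:L}\\
 e^{V(r)}|\mathcal R_k(s,\eta)|
 &\le C\B\sum_{l\ne0}\frac{|\eta-ks|}{|l|}\,e^{V(r_1)}|\widehat\rho_l(s)|\,
   e^{-\frac\lambda6r_2^{1/3}}.\label{eq:R}
\end{align}
Moreover,
\begin{equation}\label{eq:T}
 e^{W(s,r)}|\mathcal T_k(s,\eta)|\le C\B^2e^{-\frac\lambda8s^{1/3}} .
\end{equation}
\end{lemma}

\begin{proof}
We use the weight inequalities \eqref{eq:subadd}. For \eqref{eq:L}, combine
$V(r)\le V(\avg{k,ks})+\frac32\lambda|\eta-ks|^{1/3}$ with \eqref{eq:data}. For
\eqref{eq:R}, combine $V(r)\le V(r_1)+\frac\lambda2r_2^{1/3}$ with
\eqref{eq:aq-low}. In the transport term,
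$W(s,r)\le W(s,r_2)+\frac\lambda2r_1^{1/3}$ and
$|\widehat E_l(s)|\le\A e^{-\lambda r_1^{1/3}}$. By \eqref{eq:freq} and
\eqref{eq:aq-high},
\[
 e^{W(s,r)}|\mathcal T_k(s,\eta)|
 \le C\B^2(1+s)^{3d+8}\sum_{l\ne0}e^{-\frac\lambda2r_1^{1/3}}
 \le C\B^2e^{-\frac\lambda8s^{1/3}} .\qedhere
\]
\end{proof}

The factor $|\eta-ks|$ in \eqref{eq:R} produces the echoes. In the equation for
the density it is compensated by the decrease of $W$, as in \cite{IPWW24}.

\begin{lemma}[Echo estimate]\label{lem:echo}
If $k,l\ne0$, $0\le s\le t$, and $\eta=kt$, then
\[
 |\eta-ks|\,e^{W(t,r)-W(s,r)}\le C|k|^2r_2 .
\]
\end{lemma}

\begin{proof}
Put $y=(t-s)/|k|$, so that $|\eta-ks|=|k|^2y$. Since $W$ decreases in time, we
may assume $y>2r_2$. Then $l\ne k$, because $l=k$ would give $r_2\ge|k|^2y$.
The second inequality in \eqref{eq:freq} gives $1+s>2|k|^2$, and so
$t\ge|k|^2$. Furthermore,
\[
 s\le|k-l|s\le r_2+|k|^2y,\qquad t=s+|k|y\le3|k|^2y .
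\]
Thus $t=|k|^2u^3$ with $1\le u^3\le3y$. From $|k|t\le r\le\sqrt3|k|t$ we get
$|k|^2u^2\le r^{2/3}\le2|k|^2u^2$. By \eqref{eq:W-basic},
\[
 W(s,r)-W(t,r)\ge\frac\lambda8\,\frac{(t-s)|k|^2u^2}{(3|k|^2u^3)^{3/2}}
 \ge cyu^{-5/2}\ge c'y^{1/6}.
\]
The claim follows, since $ye^{-c'y^{1/6}}\le C$ and $r_2\ge1$.
\end{proof}

\section{Closing the bootstrap estimates}\label{sec:closing}

\subsection{The density}

We use the weighted Paley--Wiener theorem of Gelfand
\cite[Chapter~4]{GLS90}, in the following form. Let $\varphi(t)=e^{bt^{1/3}}$
with $b>0$, and let $K\in L^1(\R_+,\varphi\dd t)$. Suppose that
$1+\int_0^\infty e^{-zt}K(t)\dd t\ne0$ for $\re z\ge0$. Then the resolvent
kernel $G$, defined by $G+K*G=K$, belongs to $L^1(\R_+,\varphi\dd t)$.

Take $\varphi_k(t)=e^{\frac32\lambda|kt|^{1/3}}$. By \eqref{eq:data},
$\int_0^\infty|K_k|\varphi_k\dd t\le C|k|^{-2}$. Since $\varphi_k$ is
submultiplicative, the Neumann series bounds the resolvents $G_k$ uniformly for
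large $|k|$. For the finitely many other modes we use \eqref{eq:penrose} and
Gelfand's theorem. Hence
\begin{equation}\label{eq:green}
 \widehat\rho_k=S_k-G_k*S_k,\qquad
 \sup_{k\ne0}\int_0^\infty|G_k|\varphi_k\dd t\le C .
\end{equation}

Let $\eta=kt$. By \eqref{eq:R} with $V=W(s,\cdot)$, Lemma~\ref{lem:echo}, and
\eqref{eq:time},
\[
 e^{W(t,r)}\int_0^t|\mathcal R_k(s,kt)|\dd s
 \le C\B^2\sum_{l\ne0}\frac{|k|^2}{|l|^2}e^{-c|k-l|^{1/3}}\le C\B^2,
\]
where we used $|k|\le|l|(1+|k-l|)$. Together with \eqref{eq:data} and
\eqref{eq:T}, this gives $e^{W(t,\avg{k,kt})}|S_k(t)|\le C(\eps+\B^2)$. By
\eqref{eq:subadd} and monotonicity in time,
$e^{W(t,\avg{k,kt})}\le\varphi_k(t-s)e^{W(s,\avg{k,ks})}$. So \eqref{eq:green}
yields
\begin{equation}\label{eq:A}
 \A\le C(\eps+\B^2).
\end{equation}

\subsection{The profile}

Apply \eqref{eq:L} and \eqref{eq:R} with $V=W(s,\cdot)$, add \eqref{eq:T}, and
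integrate in $s$. For the reaction term use \eqref{eq:freq} and
\eqref{eq:time}. Since $W(t,r)\le W(s,r)$, we get
\begin{equation}\label{eq:Qhigh}
 |q(t)|_{W(t,\cdot)}\le C\bigl(\eps+\A+(1+t)\B^2\bigr).
\end{equation}
Next take $V=\Wl$, and note that
$e^{\Wl(r_1)}|\widehat\rho_l(s)|\le\A e^{-\frac\lambda4r_1^{1/3}}$ for
$l\ne0$. The same three estimates and \eqref{eq:freq} now give
\begin{equation}\label{eq:Qlow}
 |\partial_sq(s)|_{\Wl}\le C(\A+\B^2)e^{-\frac\lambda8s^{1/3}} .
\end{equation}

\begin{proof}[Proof of Proposition~\ref{prop:boot}]
By \eqref{eq:data}, \eqref{eq:Qhigh}, and \eqref{eq:Qlow}, we have
$\Q\le C(\eps+\A+\B^2)$. With \eqref{eq:A}, this gives
\[
 \B(T')\le C_1\bigl(\eps+\B(T')^2\bigr),\qquad0\le T'\le T,
\]
where $C_1$ does not depend on $T$. Enlarging $C_1$, we also have
$\B(0)\le C_1\eps$ by \eqref{eq:data}. If $4C_1^2\eps<1$, continuity of $\B$
forces $\B(T)\le2C_1\eps$. The bound on $h$ follows from \eqref{eq:hB}.
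\end{proof}

\section{Proof of the main theorems}\label{sec:proof}

\subsection{Global existence, tail, scattering, and damping}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Take $\eps$ so small that Proposition~\ref{prop:boot} applies,
$C_0\eps\le\eps_1/2$, and \eqref{eq:boot} holds at $T=0$ with $A=\eps_1$. Let
$T_1$ be the supremum of the times $T<T^*$ for which it holds. Suppose that
$T_1<T^*$. By Proposition~\ref{prop:boot} and continuity, every nonzero mode
satisfies the inequality in \eqref{eq:boot} on $[0,T_1]$ with $A=\eps_1/2$.
Only finitely many modes are involved up to time $T_1+1$, so \eqref{eq:boot}
holds with $A=\eps_1$ beyond $T_1$, a contradiction. Thus $T_1=T^*$.

It follows that $\|h(t)\|_t\le C_0\eps$ on $[0,T^*)$. This bounds the $C^1$
norm of $h$ on bounded intervals, so $T^*=\infty$ by Lemma~\ref{lem:local}.

Flatness and Taylor's formula give $|h|\le N!\,(w/R_w)^N\|h\|_t$ for every
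$N$. Multiply by $(R_w/2w)^N/N!$ and sum over $N$. Since $R_w\ge R/2$, we
obtain $e^{R\gamma/4}|f|\le2C_0\eps$, which is (i).

By \eqref{eq:Qlow}, the profile has a limit $q_\infty$, and
$|q(t)-q_\infty|_{\Wl}\le C\eps e^{-\lambda t^{1/3}/10}$. Since
$q(t,x,v)=\gamma^{d+2}f(t,x+tv,p)$, Fourier inversion gives (ii). Part (iii)
follows from $\A\le C_0\eps$ and summation in $k$. In all three parts we may
take $\lambda_\infty=\min\{\lambda/10,R/4\}$.
\end{proof}

\subsection{The critical size}

From now on $\mu=\mu_{\rm J}$. The function $\kappa$ in \eqref{eq:kappa} is
finite at $\zeta=1$, because $1-v_1^2\ge\gamma^{-2}$. It is continuous and
decreases strictly from $\kappa_0$ to $0$. The following computation is known
from the linear theory \cite{S94,Y15}; we include it for completeness.

\begin{lemma}\label{lem:dispersion}
Let $\bar n=\int\mu\dd p$. For $\iota=1$, condition \eqref{eq:penrose} is
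equivalent to $\kappa_0<1$. For $\iota=-1$, it is equivalent to
$\beta\bar n<1$.
\end{lemma}

\begin{proof}
Let $M_1(u)$ be the marginal of $M$ in $v_1$. It is smooth, even, positive on
$(-1,1)$, and zero elsewhere. Since $\nabla_p\mu=-\beta v\mu$, rotation
invariance gives, for $\im\zeta>0$,
\[
 \mathcal D_k(-\ii|k|\zeta)=1+\frac{\iota\,\Phi(\zeta)}{|k|^2},\qquad
 \Phi(\zeta)=\beta\int\frac{uM_1(u)}{u-\zeta}\dd u
 =\beta\int\frac{u^2M_1(u)}{u^2-\zeta^2}\dd u .
\]
The function $\Phi$ extends continuously to the real axis, and we list its real
values. For $\im\zeta>0$ it is real only on the imaginary axis, where it takes
all values in $(0,\beta\bar n)$. For $-1<\zeta<1$ its imaginary part is
$\pi\beta\zeta M_1(\zeta)$, and $\Phi(0)=\beta\bar n$. For real $|\zeta|\ge1$
it equals $-\kappa(|\zeta|)^2$. The real values therefore form the set
$[-\kappa_0^2,0)\cup(0,\beta\bar n]$. Condition \eqref{eq:penrose} says that
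this set contains no number $-\iota|k|^2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:thermal}(i)]
If $\kappa_0<1$, apply Lemma~\ref{lem:dispersion} and Theorem~\ref{thm:main}.
Let $\kappa_0\ge1$, and choose $\zeta_0\ge1$ with $\kappa(\zeta_0)=1$, so that
$\mathcal D_{e_1}(-\ii\zeta_0)=0$. Suppose that the conclusion of
Theorem~\ref{thm:main} holds, and take $f_{\rm in}=\delta\mu\cos x_1$. Then
\[
 |\mathcal N_{e_1}(s,te_1)|\le C|t-s|\,\|E(s)\|_{L^\infty}\|f(s)\|_{L^1}
 \le C\delta^2|t-s| .
\]
By \eqref{eq:volterra} and Gronwall's inequality,
$\delta^{-1}\widehat\rho_{e_1}$ converges locally uniformly as $\delta\to0$ to
the solution of
\[
 \varrho+K_{e_1}*\varrho=\frac12\int\mu\,e^{-\ii tv_1}\dd p .
\]
The assumed damping estimate makes $\varrho$ integrable on $\R_+$. Take Laplace
transforms and let $z\to-\ii\zeta_0$ from the right. We find
$\int\mu\,(\zeta_0-v_1)^{-1}\dd p=0$, which is impossible because the integrand
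is positive.
\end{proof}

\subsection{Undamped nonlinear waves}

We use the classical reduction of plasma waves to an oscillator
\cite{AP56,BGK57}. The point to check is that the waves are small in $\X_R$.

\begin{proof}[Proof of Theorem~\ref{thm:thermal}(ii)]
Choose $\zeta_0>1$ with $\kappa(\zeta_0)=1$, and let $\zeta$ be close to
$\zeta_0$. In a field $E=\phi'(x_1-\zeta t)e_1$, the quantities
$p_2,\dots,p_d$ and $\zeta p_1-\gamma+\phi$ are constant along
characteristics. The map $p_1\mapsto\zeta p_1-\gamma$ is a diffeomorphism of
$\R$. Hence there is a unique $P=p+\Pi e_1$ with
\[
 \zeta P_1-\gamma(P)=\zeta p_1-\gamma(p)+\phi ,
\]
and $P$ is constant along characteristics. So $\mu+f:=\mu(P)$ is a positive
solution of the Vlasov equation with field $E$.

In the variables $(v,w)$, the equation for $\Pi$ reads
\[
 \zeta\Pi-\Gamma=\phi,\qquad
 \Gamma:=\gamma(P)-\gamma(p)
 =\frac{2v_1\Pi+w\Pi^2}{1+\sqrt{1+2wv_1\Pi+w^2\Pi^2}} .
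\]
The derivative of $\zeta\Pi-\Gamma$ at $\Pi=0$ is $\zeta-v_1\ge\zeta-1>0$. By
the implicit function theorem, $\Gamma$ is a holomorphic function of
$(\phi,\zeta,v_1,w)$ near the compact set
$\{0\}\times\{\zeta_0\}\times[-1,1]\times[0,1]$, and
$\Gamma=v_1\phi/(\zeta-v_1)+O(\phi^2)$. We have $f=\mu\,(e^{-\beta\Gamma}-1)$,
so the Poisson equation holds if $\phi$ is a $2\pi$-periodic solution of
\[
 \phi''=\int\mu\,(e^{-\beta\Gamma}-1)\dd p=-\kappa(\zeta)^2\phi+O(\phi^2).
\]
This is an analytic oscillator. For small $\delta>0$, its solution with
$(\phi,\phi')(0)=(\delta,0)$ is periodic, nonconstant, and of size $O(\delta)$.
The period is continuous in $\zeta$ and tends to $2\pi/\kappa(\zeta)$ as
$\delta\to0$. Since $\kappa$ is strictly decreasing, the intermediate value
theorem gives $\zeta$ near $\zeta_0$ for which the period is $2\pi$.

By the local existence theorem for holomorphic differential equations, $\phi$
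extends to a strip of fixed width and is $O(\delta)$ there. Thus
$e^{-\beta\Gamma}-1$ is holomorphic and $O(\delta)$ on a fixed complex
neighborhood of $\T^d\times\HB$. Cauchy's inequalities give
\[
 \|e^{-\beta\Gamma}-1\|_{(R,R,R)}
 \le C\delta\sum_\nu\frac{(CR)^{|\nu|}}{|\nu|!}\le C\delta .
\]
By submultiplicativity, $\|f\|_{\X_R}\le C\delta$.
\end{proof}

\subsection{Optimality of the rate}

\begin{proof}[Proof of Theorem~\ref{thm:thermal}(iii)]
For small $\delta$, Theorem~\ref{thm:main} applies with $\eps=C\delta$. Let
$f_1(p)$ be the Fourier coefficient of $f_\infty$ at $k=e_1$, and put
\[
 J(z)=\int f_1(p)e^{-\ii zv_1}\dd p .
\]
This function is entire, and $|J(z)|\le Ce^{|\im z|}$.

\emph{Step 1: a lower bound.} Along characteristics, $\dot p=E$ and
$\frac{\dd}{\dd t}(x-tv)=-t\ma E$. By the damping estimate, $p$ and $x-tv$
change by at most $C\delta$ in total. Since $\mu+f$ is transported,
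\[
 |f_\infty-f_{\rm in}|\le C\delta\bigl(e^{-\beta\gamma}+\delta e^{-\beta\gamma/2}\bigr).
\]
So for small $\delta$ there is $p_0$ such that
$\re f_1\ge\frac\delta4e^{-\beta\gamma/2}$ for $|p|\ge p_0$. Let $y$ be large.
On the ball $|p-y^{1/3}e_1|\le1$ we have $\gamma\le2y^{1/3}$ and
$1-v_1\le1-v_1^2\le8y^{-2/3}$. On $|p|\le p_0$ we have $1-v_1\ge c$. Therefore
\begin{equation}\label{eq:lower}
 e^{-y}\re J(\ii y)=\int\re f_1\,e^{-y(1-v_1)}\dd p
 \ge c\delta e^{-(\beta+8)y^{1/3}}-Ce^{-cy}.
\end{equation}

\emph{Step 2: an upper bound.} Suppose that
$\|E(t)\|_{L^\infty}\le Ce^{-\Lambda t^{1/3}}$ with $\Lambda=4\beta+33$. In
this step constants may depend on $\delta$. We have
$J(t)=\widehat{q_\infty}_{e_1}(te_1)$. The profile equation and conservation of
mass give, for $t\ge0$,
\[
 |J(t)|\le|\widehat\rho_{e_1}(t)|+C\int_t^\infty(s-t)\|E(s)\|_{L^\infty}\dd s
 \le Ce^{-\frac\Lambda2t^{1/3}} .
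\]
With the principal branch, the function
$J(z)\exp(\ii z+\frac\Lambda2e^{\ii\pi/6}z^{1/3})$ is then bounded on the real
axis. It grows at most like $e^{C|z|^{1/3}}$ in the upper half-plane, so it is
bounded there by the Phragm\'en--Lindel\"of principle. At $z=\ii y$ this gives
$e^{-y}|J(\ii y)|\le Ce^{-\frac\Lambda4y^{1/3}}$. Since $\Lambda/4>\beta+8$,
this contradicts \eqref{eq:lower} as $y\to\infty$.
\end{proof}

\appendix

\section{Short-time theory and examples of data}

\begin{lemma}\label{lem:local}
For smooth flat $m$ and $h_{\rm in}$, the system \eqref{eq:lifted} has a smooth
flat solution on a maximal interval $[0,T^*)$. If $T^*<\infty$, then
$\|h(t)\|_{C^1}$ is unbounded. The corresponding $f$ is the only $C^1$ solution
of \eqref{eq:rvp} for which $\gamma^{d+1}f$ is bounded on compact time
intervals.
\end{lemma}

\begin{proof}
For a given smooth $E$, the characteristics of \eqref{eq:lifted} satisfy
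\begin{equation}\label{eq:invariance}
 \dot w=-w^2v\cdot E,\qquad
 \frac{\dd}{\dd t}(1-|v|^2-w^2)=-2w(v\cdot E)(1-|v|^2-w^2).
\end{equation}
So the flow is a smooth diffeomorphism of $\T^d\times\HB$ which preserves
$\{w=0\}$. The linear equation is solved along this flow, and flat data and
sources give a flat solution.

Let $h^0=h_{\rm in}$, and let $h^{n+1}$ solve the linear equation with the
field of $h^n$. The kernel of $\nabla\Delta^{-1}$ is integrable, so
$\|E^n\|_{C^J}\le C\|h^n\|_{C^J}$ for every $J$. Differentiating the equation
gives
\begin{align*}
 \tfrac{\dd}{\dd t}\|h^{n+1}\|_{C^1}
   &\le C(1+\|h^n\|_{C^1})(1+\|h^{n+1}\|_{C^1}),\\
 \tfrac{\dd}{\dd t}\|h^{n+1}\|_{C^J}
   &\le C_J(1+\|h^n\|_{C^J}+\|h^{n+1}\|_{C^J})\qquad(J\ge2),
\end{align*}
where $C_J$ depends only on $m$ and on the $C^{J-1}$ bounds. The iterates are
thus bounded in every $C^J$ on an interval whose length depends only on $m$ and
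$\|h_{\rm in}\|_{C^1}$. After shortening it, they contract in $C^0$. By
interpolation they converge in every $C^J$. This proves existence, flatness,
and the continuation criterion.

If $\tilde f$ is another solution, then $\tilde f-f$ is transported by the
field $\tilde E$, with source $(E-\tilde E)\cdot\nabla_p(\mu+f)$. Since
$\|E-\tilde E\|_{L^\infty}\le C\|\gamma^{d+1}(f-\tilde f)\|_{L^\infty}$,
Gronwall's inequality gives $\tilde f=f$.
\end{proof}

\begin{lemma}\label{lem:examples}
Each of the following functions belongs to $\X_R$ for small $R$:
\begin{enumerate}[(i)]
\item $n(x)e^{-\beta(x)(\gamma-u(x)\cdot p)}$, where $n,\beta,u$ are real
analytic on $\T^d$, $\beta>0$, and $|u|<1$;
\item a compactly supported Gevrey-2 function $f$ on $\T^d\times\R^d$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (i), take $h=w^{-d-2}n\exp(-\beta(1-u\cdot v)/w)$. There is $\theta>0$ such
that, around each point of $\T^d\times\HB$ with $w>0$, the function $h$ is
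holomorphic and bounded by $Ce^{-c/w}$ on the polydisc of radius $\theta$ in
$(x,v)$ and $\theta w$ in $w$. Hence
$|\partial^\nu h|\le C\nu!\,\theta^{-|\nu|}w^{-\nu_w}e^{-c/w}$. This shows that
$h$ is flat. Since $w^{-j}e^{-c/w}\le j!\,c^{-j}$, the norm \eqref{eq:norm} is
finite for small $R$.

For (ii), take $h=\chi(|v|^2+w^2)w^{-d-2}f(x,v/w)$, where $\chi$ is Gevrey-2,
vanishes near $0$, and satisfies $\chi(1)=1$. On the support of $h$ the
variable $w$ is bounded below. The Gevrey-2 class is stable under products and
under composition with analytic maps.
\end{proof}

\section{Structural estimates for the weight}

\begin{lemma}\label{lem:weight}
The functions $W(t,\cdot)$ and $\Wl$ are admissible, and
\begin{equation}\label{eq:W-basic}
 \lambda r^{1/3}\le W(t,r)\le\frac54\lambda r^{1/3},\qquad
 -\partial_tW(t,r)=\frac\lambda8\,\frac{r^{2/3}}{(r^{2/3}+t)^{3/2}} .
\end{equation}
If $V$ is admissible, $r,r_1\ge1$, $r_2\ge0$, and $r\le r_1+r_2$, then
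\begin{equation}\label{eq:subadd}
 V(r)\le V(r_1)+\tfrac32\lambda r_2^{1/3},\qquad\text{and}\qquad
 V(r)\le V(r_1)+\tfrac12\lambda r_2^{1/3}\quad\text{if }r_2\le r_1 .
\end{equation}
\end{lemma}

\begin{proof}
The assertion about $\Wl$ and the formulas \eqref{eq:W-basic} follow directly
from \eqref{eq:W}. Put $U=r^{2/3}(r^{2/3}+t)^{-1/2}\le r^{1/3}$ and
$y=r^{2/3}/(r^{2/3}+t)\in(0,1]$. Then $r\partial_ry=\frac23y(1-y)$, and
\[
 r\partial_rU=\frac{2-y}3\,U\in\bigl[0,\tfrac23r^{1/3}\bigr],\qquad
 (r\partial_r)^2U=\frac{(2-y)^2-2y(1-y)}9\,U\ge0 .
\]
So $W=\lambda r^{1/3}+\frac\lambda4U$ is convex in $\log r$, and
$\frac\lambda3r^{-2/3}\le\partial_rW\le\frac\lambda2r^{-2/3}$. Finally,
\[
 V(r)-V(r_1)\le\frac\lambda2\int_{r_1}^{r_1+r_2}u^{-2/3}\dd u
 \le\frac\lambda2\min\bigl\{3r_2^{1/3},\ r_2r_1^{-2/3}\bigr\},
\]
which gives \eqref{eq:subadd}.
\end{proof}

\end{document}
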